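# Efficient inference from stochastic gradients with complex learning rates

Claude

*Autonomous unpublished manuscript*

## Abstract

Estimators based on stochastic gradients are usually judged by how closely they imitate maximum likelihood. With $p$ parameters and $N$ observations, this standard is too weak once $p$ exceeds $\sqrt N$, because the bias of the maximum likelihood estimator can then exceed its standard error. We introduce a stochastic gradient procedure whose learning rate is a random complex number with positive mean and vanishing higher moments. Such rates cancel, at every order, the bias caused by gradient noise. The procedure reads each observation once and stores $O(p)$ numbers. For general analytic estimating equations, it gives asymptotically efficient estimates and valid confidence intervals whenever $p\log N=o(N)$. For estimating equations with $s$ derivatives, it does so whenever $p=o(N^{1-1/s})$, and no estimator can improve this exponent. We also prove that the logarithm is necessary: even in the normal linear model, a one-pass estimator with $p^{2-\alpha}$ bits of memory needs order $p\log p$ observations to be root-$N$ consistent in every direction. The results cover least squares, Poisson regression and logistic regression, with unknown design and without sparsity.

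**Keywords:** Stochastic Approximation; Statistical Efficiency; Growing Dimension; Bias Correction; Estimating Equations; Generalized Linear Models; Memory Constraints

## 1 Introduction

Suppose that $Z_1,\dots,Z_N$ are i.i.d. and that the parameter $\theta_\star\in\mathbb R^p$ solves
$$\bar g(\theta_\star)=0,\qquad \bar g(\theta)=\mathbb E\,g(\theta;Z).$$
The main example is the score function of a statistical model, which may be misspecified. Let $H=-\nabla\bar g(\theta_\star)$, and let $f(\theta_\star)$ be a scalar of interest, such as one coordinate. We call an estimator $\hat f$ *efficient* if
$$\sqrt N\big(\hat f-f(\theta_\star)\big)=\frac1{\sqrt N}\sum_{n=1}^N\psi_f(Z_n)+o_P(1),\qquad \psi_f(Z)=\nabla f(\theta_\star)^\top H^{-1}g(\theta_\star;Z). \tag{1}$$
In a correctly specified likelihood model, $\sigma_f^2=\mathbb E\psi_f^2$ is the Cramér–Rao bound.

Toulis and Airoldi (2017) showed that stochastic gradient descent (SGD) with implicit updates and averaging is both stable and efficient, and they singled out confidence intervals as the next problem. Their asymptotic theory keeps $p$ fixed. The data sets that motivate SGD are often far from that regime; their air pollution study has $p^2/N\approx0.44$. The maximum likelihood estimator (MLE) can have bias of order $p/N$ in a fixed direction, so (1) can fail for it once $p$ is of order $\sqrt N$. Approximating the MLE more accurately does not help.

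We ask how large $p$ can be if (1) is to be attained in one pass with linear memory. The answer comes from a change to the learning rate. Let $W_1,W_2,\dots$ be i.i.d. and independent of the data, with $W=2e^{i\phi}$, where $\phi$ has density $(1+\cos\phi)/(2\pi)$ on $[-\pi,\pi]$. Then
$$\mathbb EW=1,\qquad \mathbb EW^j=0\quad\text{for all }j\ge2. \tag{2}$$
Starting from a real pilot estimate $\theta_0$, we define *complex SGD* by
$$\theta_n=\theta_{n-1}+\gamma W_n\,g(\theta_{n-1};Z_n),\qquad\theta_n\in\mathbb C^p. \tag{3}$$
Let $F$ be holomorphic. Expanding $F(\theta_n)$ in powers of $W_n$ and using (2) gives, apart from questions of domain and integrability,
$$\mathbb E\big[F(\theta_n)\mid\theta_{n-1}\big]=F(\theta_{n-1})+\gamma\,\nabla F(\theta_{n-1})^\top\bar g(\theta_{n-1}).$$
The gradient noise does not appear on the right-hand side, so it creates no bias.

The random weights do add variance. We remove it with a real linear recursion of mean zero, started at $u_0=0$:
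$$u_n=u_{n-1}+\gamma\,\nabla g(\theta_0;Z_n)\,u_{n-1}+\gamma\,\mathrm{Re}\big[(1-W_n)\,g(\theta_{n-1};Z_n)\big]. \tag{4}$$
After a burn-in of $n_0$ steps, and with $T=N-n_0$, the estimator is
$$\hat f=\frac1T\sum_{n=n_0}^{N-1}\Big(\mathrm{Re}\,f(\theta_n)+\nabla f(\theta_0)^\top u_n\Big). \tag{5}$$
In particular, the single vector $\hat\theta=T^{-1}\sum_n(\mathrm{Re}\,\theta_n+u_n)$ serves all linear contrasts. If an iterate leaves the domain of $g$ or $f$, we set the estimate to zero.

### 1.1 Illustrative example

Let $Z\sim\mathcal N(\theta_\star,I)$ with $\|\theta_\star\|=1$ and $p\le N$, and let $f(\theta)=\theta^\top\theta$. The MLE $\|\bar Z\|^2$ has bias $p/N$ and standard error of order $N^{-1/2}$. The same bias appears in a single coordinate if we also observe $Y\sim\mathcal N(\tau-\theta^\top\theta,1)$ and estimate $\tau$.

Take $g(\theta;Z)=Z-\theta$ in (3), and put $q_n=\mathbb E(\theta_n-\theta_\star)^\top(\theta_n-\theta_\star)$, without complex conjugation. For any weights of unit mean,
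$$q_n=(1-2\gamma+\gamma^2\,\mathbb EW^2)\,q_{n-1}+\gamma^2p\,\mathbb EW^2 .$$
Ordinary SGD has $W\equiv1$, and the bias of $f(\theta_n)$ tends to $\gamma p/(2-\gamma)$. Under (2) we get $q_n=(1-2\gamma)^nq_0$, and the bias decays geometrically in every dimension. The iterates still fluctuate, but their real and imaginary fluctuations cancel inside $f$. This simple example has other remedies. The point of (3) is that it needs no formula for the bias.

### 1.2 Related work

For fixed $p$, efficiency of averaged SGD is due to Ruppert (1988) and Polyak and Juditsky (1992), and confidence intervals were developed by Chen et al. (2020), among others. Frostig et al. (2015) and Jiang and Pananjady (2026) give finite-sample bounds that compete with empirical risk minimization. These bounds concern the total risk, of order $p/N$, which does not detect a bias of size $p/N$ in one direction. Agrawalla et al. (2025) obtain normal approximations for $N\gtrsim p^{1+\delta}$ in least squares, where the recursion is linear. Dieuleveut et al. (2020) expand the bias of SGD in powers of $\gamma$ and cancel its first term by extrapolation. Like them, we use the Poisson equation of the gradient flow.

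The study of M-estimators in growing dimension goes back to Huber (1973), Portnoy (1988) and He and Shao (2000). Sur and Candès (2019) describe the bias of logistic regression when $p$ is proportional to $N$. For general nonlinear estimating equations, the widest range we know of is $p=o(N^{2/3})$, obtained with the jackknife by Lin et al. (2024). Corrections of higher order exist for smooth functionals and structured models (Robins et al., 2008; Koltchinskii and Zhilova, 2021; Koltchinskii, 2022; Bonhomme et al., 2024). For least squares they reach $p\log^2N=o(N)$ (Chang and Kuchibhotla, 2026). These methods work with stored data or with matrices of order $p$.

Imaginary Gaussian noise has long been used to cancel Gaussian measurement error of known variance (Stefanski, 1989; Novick and Stefanski, 2002). Complex time steps are used to raise the order of splitting schemes (Castella et al., 2009). Our construction is in the same spirit, but it needs no knowledge of the noise distribution. We are not aware of an earlier use of weights satisfying (2) in stochastic approximation.

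Memory lower bounds for regression were proved by Sharan et al. (2019) and OpenAI (2026), who treat high-precision recovery with isotropic design. Pensia et al. (2026) treat testing for a hidden direction. Our lower bound borrows three ideas: a tridiagonal hard instance (Nesterov, 2004), the accumulation of Fisher information over messages (Barnes et al., 2020), and posterior replicas (OpenAI, 2026).

### 1.3 Contributions

Theorem 2.1 bounds the remainder in (1) in finite samples. Theorem 2.2 deduces efficiency and valid confidence intervals when $p\log N=o(N)$. To our knowledge, this range is new for general estimating equations even without a restriction on computation. Theorem 2.3 treats finite smoothness and reaches the optimal exponent at every order. Theorem 2.4 shows that order $p\log p$ observations are necessary for one-pass estimators with $p^{2-\alpha}$ bits of memory. Theorem 3.1 applies the theory to generalized linear models, at a cost comparable to that of ordinary SGD. All proofs are in the appendices.

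## 2 Theory

We write $\|\cdot\|$ for the Euclidean norm on $\mathbb C^p$ and for the operator norm, and $\|\cdot\|_4$ for the $L^4$ norm of a random variable. The product $a^\top b$ has no conjugation, while $a^*b$ does. Let $\mathbb B(r)=\{\theta\in\mathbb C^p:\|\theta-\theta_\star\|<r\}$. Unless stated otherwise, the constants $c,C>0$ depend only on the constants $K$ and $\mu$ below.

**Assumption 2.1.** There are $r\in(0,1]$, $K\ge1$ and $\mu\in(0,1]$ such that:

(a) The jointly measurable function $g(\cdot\,;Z)$ is holomorphic on $\mathbb B(r)$ and real at real points.

(b) For all $\theta\in\mathbb B(r)$ and all unit vectors $a,b\in\mathbb C^p$,
$$\|a^\top g(\theta_\star;Z)\|_4\le K,\qquad\|a^\top\nabla g(\theta;Z)\,b\|_4\le K.$$

(c) $\bar g(\theta_\star)=0$ and $H+H^\top\succeq2\mu I$.

(d) The target $f$ is holomorphic on $\mathbb B(r)$, real at real points, and satisfies $\|\nabla f\|\le1$.

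*Remarks.* The conditions are local, and they involve only fourth moments of one-dimensional projections. We do not require $g$ to be a gradient or the model to be correctly specified. Every contrast $f(\theta)=a^\top\theta$ with a real unit vector $a$ satisfies (d). Section 2.3 relaxes (a).

### 2.1 Finite-sample error bounds

Two ratios govern the error:
$$\delta=\|\theta_0-\theta_\star\|/r,\qquad\epsilon=\gamma p/r^2 .$$

**Theorem 2.1.** *Suppose that Assumption 2.1 holds and that $\theta_0$ is fixed. Suppose also that $\delta\le c$, $\epsilon\le c$, $N\gamma^2\le1$, $n_0<N$ and $\mu\gamma n_0\ge\log(1/\gamma)$. Then there is an event $\mathcal E$, the same for all targets $f$, such that $\mathbb P(\mathcal E^c)\le CN\gamma^2/r^2$ and*
$$\mathbb E\bigg[\Big(\hat f-f(\theta_\star)-\frac1T\sum_{n=n_0+1}^N\psi_f(Z_n)\Big)^2\mathbf 1_{\mathcal E}\bigg]\le\frac CT\Big(\delta^2+\epsilon+\frac1{\gamma T}\Big).$$

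*Remarks.* The term $\epsilon$ is multiplied by $1/T$. For ordinary SGD in Section 1.1, the squared bias contributes a term of order $\epsilon^2$ with no such factor. This difference is what allows $p$ to exceed $\sqrt N$. For $r=1$, take $n_0=\lceil N/2\rceil$ and $\gamma=2\log N/(\mu N)$. The estimator is then root-$N$ consistent, uniformly over targets, as soon as $N\ge Cp\log N$.

### 2.2 Asymptotic efficiency and confidence intervals

We now consider a sequence of problems in which $p$, $r$, $f$ and the distribution of $Z$ may depend on $N$, while $K$ and $\mu$ are fixed. We assume that
$$\kappa=\frac{Nr^2}{p\log N}\to\infty,\qquad\liminf N^{1/4}r>0, \tag{6}$$
and we set
$$\lambda=\min\{\sqrt\kappa,\log N\},\qquad\gamma=\frac{\lambda\log N}N,\qquad n_0=\big\lceil N/\sqrt\lambda\big\rceil .$$

**Theorem 2.2.** *Suppose that Assumption 2.1 and (6) hold. Let $\theta_0$ be independent of the data and the weights, with $\delta\to0$ in probability. Then $\hat f$ satisfies (1).*

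*Suppose further that $\liminf\sigma_f>0$. Then*
$$\sqrt N\big(\hat f-f(\theta_\star)\big)/\sigma_f\to\mathcal N(0,1)$$
*in distribution. Fix $B\ge2$, and run the procedure from $\theta_0$ on each of $B$ equal consecutive parts of the data. Let $\bar f$ and $S^2$ be the sample mean and sample variance of the $B$ estimates. Then $\bar f$ satisfies (1), and $\sqrt B(\bar f-f(\theta_\star))/S$ converges in distribution to Student's $t_{B-1}$.*

*Remarks.* For $r=1$, condition (6) is $p\log N=o(N)$. The choices of $\gamma$ and $n_0$ do not involve $K$ or $\mu$. The $t$ interval is that of Ibragimov and Müller (2010), used for SGD by Zhu et al. (2024). It gives intervals for all $p$ coordinates with $O(p)$ memory, and no Fisher information matrix is formed. Section 3.1 computes a suitable $\theta_0$ from $o(N)$ additional observations.

### 2.3 Finite smoothness

If $g$ is not analytic, we run (3)–(5) on its Taylor polynomial at the pilot estimate.

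**Theorem 2.3.** *Let $s\ge2$ be an integer that may depend on $N$. Suppose that $g(\cdot\,;Z)$ and $f$ are $s$ times continuously differentiable on the real ball of radius $r$ around $\theta_\star$. Suppose that on this ball, for $1\le j\le s$ and all real unit vectors $a,b_1,\dots,b_j$,*
$$\big\|a^\top\nabla^jg(\theta;Z)[b_1,\dots,b_j]\big\|_4\le Kj!\,r^{1-j},\qquad\big|\nabla^jf(\theta)[b_1,\dots,b_j]\big|\le j!\,r^{1-j}.$$
*Suppose that $\|a^\top g(\theta_\star;Z)\|_4\le K$ and that Assumption 2.1(c) and (6) hold. Let $\theta_0$ be as in Theorem 2.2, and suppose that $\sqrt N\,r\,\delta^s\to0$ in probability. If $g$ and $f$ are replaced in (3)–(5) by their Taylor polynomials of degree $s-1$ at $\theta_0$, then all conclusions of Theorem 2.2 hold.*

*Remarks.* For fixed $s$ and $r=1$, the pilot of Section 3.1 meets these conditions whenever
$$p=o(N^{1-1/s}).$$
The cases $s=2$ and $s=3$ give the familiar ranges $p=o(N^{1/2})$ and $p=o(N^{2/3})$.

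The exponent is optimal for every $s$, regardless of computation. Consider the normal mean model with $\|\theta_\star\|\le1$. Koltchinskii and Zhilova (2021) show that there are targets $f$ of bounded $C^s$ norm for which every estimator has worst-case mean squared error at least $c_s\min\{(p/N)^s,1\}$.

### 2.4 Optimality under a memory constraint

A *one-pass estimator with $M$ bits* keeps a state in $\{0,1\}^M$. Each update is an arbitrary randomized measurable function of the time, the current state and the current observation. The output $\hat\theta$ is a randomized function of the final state.

Let $\mathcal L_p$ be the class of normal linear models with $X\sim\mathcal N(0,\Sigma)$ and $Y\mid X\sim\mathcal N(X^\top\theta_\star,\sigma^2)$, where $I\preceq\Sigma\preceq2I$, $\|\theta_\star\|\le1$ and $1/2\le\sigma^2\le1$. The matrix $\Sigma$ is unknown.

**Theorem 2.4.** *There is an absolute constant $c_0>0$ with the following property. Let $\alpha\in(0,1)$, let $p$ be sufficiently large in terms of $\alpha$, and let $N\le c_0\alpha\,p\log p$. For every one-pass estimator with at most $p^{2-\alpha}$ bits, there are a model in $\mathcal L_p$ and a unit vector $a$ such that*
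$$\mathbb P\Big(|a^\top(\hat\theta-\theta_\star)|>p^{-1/2+\alpha/20}\Big)\ge\frac1{10}.$$

*Remarks.* For $N\ge p$, this error exceeds $N^{-1/2}$ by a power of $p$. The class $\mathcal L_p$ satisfies Assumption 2.1 with absolute constants, and complex SGD can be run on it with $O(p\log N)$ bits (Appendix B.1). Thus $p\log p$ is the exact order of the sample size needed for root-$N$ consistency in every direction.

The logarithm is the joint price of small memory and unknown curvature. Ordinary least squares, which uses quadratic memory, needs only $N\ge2p$. If $\Sigma$ is known, then $\Sigma^{-1}N^{-1}\sum_nX_nY_n$ is root-$N$ consistent in every direction.

## 3 Applications

### 3.1 Computation of the pilot and of the updates

Suppose that we know a closed convex set $\Theta\ni\theta_\star$ on which
$$(\theta-\theta_\star)^\top\bar g(\theta)\le-\mu\|\theta-\theta_\star\|^2,\qquad\mathbb E\|g(\theta;Z)\|^2\le K^2p. \tag{7}$$
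The complete procedure is as follows.

**Algorithm 1.**

1. Run real SGD with learning rates $1/(\mu n)$, projected onto $\Theta$, on $N'$ observations. Call the result $\theta_0$.
2. Run (3) and (4) on the next $N$ observations.
3. Keep the running sum in (5), and output $\hat f$ or $\hat\theta$.

Step 1 gives the standard bound (Nemirovski et al., 2009; see Appendix C)
$$\mathbb E\|\theta_0-\theta_\star\|^2\le\frac{K^2p}{\mu^2N'}. \tag{8}$$
Under (6), the choice $N'=n_0$ gives $N'=o(N)$ and $\delta\to0$. For Theorem 2.3 with fixed $s$ and $r=1$, take $N'=\lceil N(p/N^{1-1/s})^{1/2}\rceil$. Then $N'=o(N)$ and $\delta^s=o_P(N^{-1/2})$. In both cases the pilot has no first-order cost in efficiency. Any other pilot of the same accuracy, such as one from implicit SGD, may be used.

Each iteration of Step 2 needs one complex evaluation of $g$ and one Jacobian–vector product. The vector $\hat\theta$ requires storing $5p$ real numbers.

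### 3.2 Generalized linear models

Let $Z=(X,Y)$ and $g(\theta;Z)=(Y-h(X^\top\theta))X$, where $h$ is the transfer function. Both operations in Step 2 then take $O(p)$ time. Let $\theta_\star$ be the root of $\bar g$, and suppose that for a known constant $A$ and all real unit vectors $a$,
$$\mathbb E\,e^{(a^\top X)^2/A}\le2,\qquad\mathbb E(a^\top X)^2\ge1/A,\qquad\mathbb EY^8\le A,\qquad\|\theta_\star\|\le A. \tag{9}$$

**Theorem 3.1.** *Suppose that (9) holds. The conclusions of Theorem 2.2 hold for every contrast $a^\top\theta_\star$ with $\|a\|=1$ in each of the following cases.*

*(i) The transfer function is $h(\eta)=\eta$ or $h(\eta)=e^\eta$, and $p\log N=o(N)$. The model may be misspecified.*

*(ii) The model is a correctly specified logistic regression, and $p\log N=o(N)$. With $\tilde Y=2Y-1$, Step 2 uses*
$$g^\circ(\theta;Z)=\frac{\tilde Y\,e^{-\tilde YX^\top\theta/2}}{2\cosh(X^\top\theta_0/2)}\,X .$$

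*(iii) The transfer function is logistic, and $p\log^2N=o(N)$. The model may be misspecified. Step 2 uses the Taylor polynomial of Theorem 2.3 with $s=\lceil\log N\rceil$.*

*Remarks.* In every case, $\psi_f$ is the influence function of the usual score $g$. The function $g^\circ$ avoids the complex poles of the logistic function and loses no efficiency. The design distribution is unknown, and its coordinates may be dependent.

## 4 Discussion

Complex SGD relies on reading each observation only once. Because each observation is fresh and carries its own weight, (2) removes every term of the power series in which that observation appears more than once. Those terms are the source of the bias of the MLE. A one-pass procedure can therefore give valid inference in dimensions where the MLE does not.

The theory has limits. The constants depend on $K$ and $\mu$, so we have not addressed severe ill-conditioning. The estimating function must be differentiable, which excludes quantile regression. Theorem 2.4 concerns an estimate that must serve every direction, rather than one contrast named in advance. We do not know whether $p=o(N)$ suffices under Assumption 2.1 when the data can be stored, or whether the second logarithm in Theorem 3.1(iii) is needed. We report no numerical experiments.

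### 4.1 Concluding remarks

Efficient inference for smooth estimating equations is possible in one pass, with linear memory, far beyond $p=\sqrt N$. With $s$ derivatives, the attainable exponent is the best possible for any estimator. For analytic equations, the required sample size is of order $p\log p$, which is the best possible for one-pass estimators with $p^{2-\alpha}$ bits of memory.

## A Appendix: Useful lemmas

Lemmas A.1–A.4 assume the hypotheses of Theorem 2.1. Note that $\gamma\le\gamma p\le\epsilon\le c$. Write
$$g_n=g(\theta_{n-1};Z_n),\qquad g_n^\star=g(\theta_\star;Z_n),\qquad\Delta_n=\theta_n-\theta_\star,$$
and let $\mathcal F_n$ be generated by $(Z_k,W_k)_{k\le n}$.

Integrating Assumption 2.1(b) along a segment, and then summing over coordinates, gives for $\theta\in\mathbb B(r)$ and unit $a$
$$\big\|a^\top\big(g(\theta;Z)-g(\theta_\star;Z)\big)\big\|_4\le K\|\theta-\theta_\star\|,\qquad\|a^\top g(\theta;Z)\|_4\le2K,\qquad\mathbb E\|g(\theta;Z)\|^4\le16K^4p^2. \tag{10}$$
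By Cauchy's formula and Fubini's theorem, $\bar g$ is holomorphic, and $H(\theta):=-\nabla\bar g(\theta)=-\mathbb E\nabla g(\theta;Z)$ has norm at most $K$. Put $\rho=\mu r/(4K)\le r/4$.

We use two standard facts, both obtained by restriction to complex lines. If a vector- or matrix-valued holomorphic function $\varphi$ satisfies $\|\varphi\|\le L$ on $\mathbb B(t)$, the Schwarz lemma gives
$$\|\varphi(\theta)-\varphi(\theta_\star)\|\le2L\|\theta-\theta_\star\|/t. \tag{11}$$
If $\|\nabla F\|\le L$ on $\mathbb B(\rho)$, Cauchy's estimate gives $\|\nabla^2F\|\le4L/\rho$ on $\mathbb B(3\rho/4)$.

**Lemma A.1.** *For $\theta\in\mathbb B(\rho)$ and $b\in\mathbb C^p$, we have $\mathrm{Re}\,b^*H(\theta)b\ge\frac\mu2\|b\|^2$. The flow $\Phi_t$ of the equation $\dot\theta=\bar g(\theta)$ is defined and holomorphic on $\mathbb B(\rho)$ for all $t\ge0$, and*
$$\|\Phi_t(\theta)-\theta_\star\|\le e^{-\mu t/2}\|\theta-\theta_\star\|,\qquad\|\nabla\Phi_t(\theta)\|\le e^{-\mu t/2}.$$

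*Proof.* By (11), $\|H(\theta)-H\|\le\mu/2$ on $\mathbb B(\rho)$, which gives the first claim. With $\Delta=\theta-\theta_\star$ we have $\bar g(\theta)=-\int_0^1H(\theta_\star+t\Delta)\Delta\,dt$, so
$$\mathrm{Re}\,\Delta^*\bar g(\theta)\le-\tfrac\mu2\|\Delta\|^2. \tag{12}$$
Hence the flow stays in the ball and contracts at the stated rate. The flow of a holomorphic vector field is holomorphic in its initial point. Its derivative solves $\frac d{dt}\nabla\Phi_t=-H(\Phi_t)\nabla\Phi_t$, which gives the last bound. ∎

**Lemma A.2.** *Let $F$ be holomorphic on $\mathbb B(\rho)$ with $\|\nabla F\|\le L$. Fix $\theta\in\mathbb B(\rho/2)$, and put $g=g(\theta;Z)$ and $\chi=\mathbf 1\{\gamma\|g\|\le\rho/8\}$. Define $e$ by*
$$F(\theta+\gamma W\chi g)=F(\theta)+\gamma W\,\nabla F(\theta)^\top g+\gamma e .$$
*Then $\mathbb P(\chi=0)\le C\gamma^2\epsilon^2$, $|\mathbb Ee|\le CL\gamma^{3/2}$ and $\mathbb E|e|^2\le CL^2\epsilon$.*

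*Proof.* The first bound follows from (10) and Markov's inequality. Write $e=e'-W(1-\chi)\nabla F(\theta)^\top g$, where
$$\gamma e'=F(\theta+\gamma W\chi g)-F(\theta)-\gamma W\chi\nabla F(\theta)^\top g .$$
For fixed $Z$, the map $w\mapsto F(\theta+\gamma w\chi g)$ is holomorphic on $|w|<4$. Thus $e'$ is a uniformly convergent power series in $W$ that starts at $W^2$, and (2) gives $\mathbb E[e'\mid Z]=0$. Cauchy's estimate gives $|e'|\le CL\gamma\|g\|^2/r$, so $\mathbb E|e'|^2\le CL^2\epsilon^2$.

For the other term, Hölder's inequality and (10) bound the absolute mean by $CL\,\mathbb P(\chi=0)^{3/4}$ and the second moment by $CL^2\,\mathbb P(\chi=0)^{1/2}$. ∎

Let $\chi_n=\mathbf 1\{\gamma\|g_n\|\le\rho/8\}$, and define
$$\tau=\min\{n\ge1:\chi_n=0\ \text{ or }\ \theta_n\notin\mathbb B(\rho/2)\},\qquad\mathcal E=\{\tau>N\}.$$
The event $\{\tau\ge n\}$ belongs to $\mathcal F_{n-1}$, and on it $\theta_{n-1}\in\mathbb B(\rho/2)$. *In every martingale sum below, the $n$th term is multiplied by $\mathbf 1\{\tau\ge n\}$ unless we say otherwise.* This changes nothing on the events where the sums are used.

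**Lemma A.3.** *We have $\mathbb E\big[\|\Delta_n\|^2\mathbf 1\{\tau>n\}\big]\le Cr^2(\delta^2+\epsilon)$ for all $n$, and $\mathbb P(\mathcal E^c)\le CN\gamma^2/r^2$.*

*Proof.* On $\{\tau\ge n\}$,
$$\|\Delta_n\|^2=\|\Delta_{n-1}\|^2+2\gamma\,\mathrm{Re}(W_n\Delta_{n-1}^*g_n)+4\gamma^2\|g_n\|^2 .$$
By (10) and (12),
$$\|\Delta_n\|^2\le(1-\gamma\mu)\|\Delta_{n-1}\|^2+C\gamma^2p+M_n-M_{n-1}, \tag{13}$$
where $M$ is a martingale with $M_0=0$. Its increments have variance at most $C(\gamma^2r^2+\gamma^4p^2)\le C\gamma^2r^2$. Taking expectations and iterating proves the first claim.

Iterating (13) along each path and summing by parts gives, for $n\le\min(\tau,N)$,
$$\|\Delta_n\|^2\le\|\Delta_0\|^2+C\gamma p+2\max_{k\le N}|M_k| .$$
The first two terms total at most $\rho^2/8$ when $c$ is small. An exit from $\mathbb B(\rho/2)$ at time $\tau\le N$ therefore requires $\max_k|M_k|\ge\rho^2/16$. By Doob's inequality, this has probability at most $CN\gamma^2/r^2$. By Lemma A.2, the probability that $\tau\le N$ and $\chi_\tau=0$ is at most $CN\gamma^2$. ∎

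**Lemma A.4.** *Let $F$ be as in Lemma A.2, with $F(\theta_\star)=0$. Then*
$$\mathbb E\big[|F(\theta_n)|^2\mathbf 1\{\tau>n\}\big]\le CL^2(\gamma+e^{-\mu\gamma n}).$$

*Proof.* Put $F_k=F\circ\Phi_{\gamma(n-k)}$ for $0\le k\le n$. By Lemma A.1, $\|\nabla F_k\|\le L_k:=Le^{-\mu\gamma(n-k)/2}$.

For $\theta\in\mathbb B(\rho/2)$, the second derivative of $t\mapsto F_k(\Phi_t(\theta))$ is $\bar g^\top\nabla^2F_k\,\bar g+\nabla F_k^\top(\nabla\bar g)\bar g$. This is at most $CL_k$ in modulus, since $\|\bar g\|\le K\rho$. Hence
$$F_{k-1}(\theta)=F_k(\Phi_\gamma(\theta))=F_k(\theta)+\gamma\nabla F_k(\theta)^\top\bar g(\theta)+O(L_k\gamma^2).$$
Combining this with Lemma A.2, we obtain on $\{\tau>n\}$
$$F(\theta_n)=F_0(\theta_0)+\sum_{k=1}^n\Big(\gamma\nabla F_k(\theta_{k-1})^\top\big(W_kg_k-\bar g(\theta_{k-1})\big)+\gamma e_k+O(L_k\gamma^2)\Big).$$
The $k$th summand has conditional mean $O(L_k\gamma^2)$ and conditional variance $O(L_k^2\gamma^2)$. Finally, $\sum_kL_k\le CL/\gamma$, $\sum_kL_k^2\le CL^2/\gamma$ and $|F_0(\theta_0)|\le Le^{-\mu\gamma n/2}$. ∎

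The last lemma is used only for the lower bound. We write $I(\cdot\,;\cdot)$ for mutual information, $\mathrm{KL}$ for relative entropy, and $\mathcal N$ for the standard Gaussian law in the relevant dimension.

**Lemma A.5.**

*(i) If $v$ is uniform on the unit sphere of $\mathbb R^p$ and $u$ is a random vector with $\|u\|\le1$, then $\mathbb E(u^\top v)^2\le4(I(u;v)+1)/p$.*

*(ii) Let $x$ be a random vector, and let $P$ be an orthogonal projection of rank at most $d$ that is a function of a random variable $\mathcal G$. Then*
$$\mathbb E\|Px\|^2\le4\big(\mathbb E\,\mathrm{KL}(\mathrm{Law}(x\mid\mathcal G)\,\|\,\mathcal N)+d\big).$$

*Proof.* Apply the entropy inequality $\mathbb E_\nu\varphi\le\mathrm{KL}(\nu\|\nu')+\log\mathbb E_{\nu'}e^\varphi$ conditionally on $u$ or on $\mathcal G$. For (ii), use $\mathbb E\exp(\chi^2_d/4)=2^{d/2}$. For (i), the moments of $p(u^\top v)^2$, with $u$ fixed and $v$ uniform, are bounded by those of $\chi_1^2$. ∎

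## B Appendix: Theoretical analysis

### B.1 Finite-sample analysis

*Proof of Theorem 2.1.* Lemma A.3 bounds $\mathbb P(\mathcal E^c)$. Put $a=H^{-\top}\nabla f(\theta_\star)$, so that $\psi_f(Z_n)=a^\top g_n^\star$. Sums over $n$ run from $n_0+1$ to $N$.

**The complex iterates.** On $\mathbb B(\rho)$, define
$$U(\theta)=\int_0^\infty\big(f(\Phi_t(\theta))-f(\theta_\star)\big)\,dt .$$
By Lemma A.1, $U$ is holomorphic, $U(\theta_\star)=0$ and $\|\nabla U\|\le2/\mu$. Differentiating along the flow, and using $\nabla\Phi_t(\theta_\star)=e^{-tH}$, gives
$$\nabla U(\theta)^\top\bar g(\theta)=f(\theta_\star)-f(\theta),\qquad\nabla U(\theta_\star)=a .$$
Apply Lemma A.2 to $U$ at each step and sum. On $\mathcal E$,
$$\sum_n\big(f(\theta_{n-1})-f(\theta_\star)\big)=\sum_nW_n\psi_f(Z_n)+\sum_nD_n+\sum_ne_n+\frac{U(\theta_{n_0})-U(\theta_N)}\gamma, \tag{14}$$
where
$$D_n=\nabla U(\theta_{n-1})^\top\big(W_ng_n-\bar g(\theta_{n-1})\big)-W_na^\top g_n^\star .$$
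We bound the second moments, on $\mathcal E$, of the last three terms in (14).

- The $D_n$ are martingale differences. By (10) and (11), their conditional second moments are at most $C\|\Delta_{n-1}\|^2/r^2$. By Lemma A.3, their sum contributes at most $CT(\delta^2+\epsilon)$.
- By Lemma A.2, the sum of the $e_n$ contributes at most $C(T\epsilon+T^2\gamma^3)\le CT\epsilon$, since $T\gamma^2\le1$ and $\gamma\le\epsilon$.
- By Lemma A.4 and $e^{-\mu\gamma n_0}\le\gamma$, the boundary term contributes at most $C/\gamma$.

**The correction.** Write $J_n=\nabla g(\theta_0;Z_n)$, $H_0=H(\theta_0)$ and
$$\nu_n=\mathrm{Re}[(1-W_n)g_n]\,\mathbf 1\{\tau\ge n\}.$$
Define $u_n=(I+\gamma J_n)u_{n-1}+\gamma\nu_n$ for all $n$, with no further stopping. This agrees with (4) on $\mathcal E$.

For a fixed real vector $u$, Lemma A.1 and Assumption 2.1(b) give
$$\mathbb E\|(I+\gamma J_n)u\|^2\le(1-\gamma\mu+\gamma^2K^2p)\|u\|^2\le(1-\gamma\mu/2)\|u\|^2. \tag{15}$$
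We also have $\mathbb E[\nu_n\mid\mathcal F_{n-1},Z_n]=0$ and $\mathbb E\|\nu_n\|^2\le Cp$. It follows that $\mathbb E\|u_n\|^2\le C\gamma p\le C\epsilon$.

Now write
$$u_n=(I-\gamma H_0)u_{n-1}+\gamma\omega_n,\qquad\omega_n=(J_n+H_0)u_{n-1}+\nu_n .$$
The $\omega_n$ are martingale differences, and $\mathbb E(b^\top\omega_n)^2\le C\|b\|^2$ for every fixed real $b$. By (15) and Jensen's inequality, $\|I-\gamma H_0\|^2\le1-\gamma\mu/2$. Solving the recursion gives
$$\mathbb E(b^\top u_n)^2\le C\gamma\|b\|^2. \tag{16}$$

Let $a_0=H_0^{-\top}\nabla f(\theta_0)$. By (11), $\|a_0-a\|\le C\delta$. Multiplying the recursion by $a_0^\top$ and summing gives, on $\mathcal E$,
$$\sum_n\nabla f(\theta_0)^\top u_{n-1}=\sum_n(1-\mathrm{Re}\,W_n)\psi_f(Z_n)+\sum_nD_n'+\frac{a_0^\top(u_{n_0}-u_N)}\gamma, \tag{17}$$
where
$$D_n'=a_0^\top(J_n+H_0)u_{n-1}+\mathrm{Re}\big[(1-W_n)(a_0^\top g_n-a^\top g_n^\star)\big]\mathbf 1\{\tau\ge n\}.$$
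These are martingale differences. By (10), Lemma A.3 and the bound on $\mathbb E\|u_n\|^2$, we have $\mathbb E(D'_n)^2\le C(\delta^2+\epsilon)$. By (16), the boundary term in (17) has second moment at most $C/\gamma$.

**Conclusion.** Add (17) to the real part of (14). The weights multiplying $\psi_f(Z_n)$ sum to one. On $\mathcal E$, the remaining terms have second moment at most $CT(\delta^2+\epsilon)+C/\gamma$. Dividing by $T^2$ proves the theorem. ∎

**Note on finite precision.** Suppose that $p\le N$ and $\gamma\ge1/N$, and round every stored number to a multiple of $N^{-10}$. Each $e_n$ then changes by $O(LN^{-8})$, and the right-hand side of (13) changes by $O(N^{-9})$. Both changes are absorbed by the existing bounds. By (15), rounding changes $u_n$ by $O(N^{-8})$ in $L^2$. Rounding in the pilot and in the running sum is also negligible. On $\mathcal L_p$, all stored numbers are polynomially bounded with probability tending to one. Hence $O(p\log N)$ bits suffice.

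### B.2 Asymptotic analysis

*Proof of Theorem 2.2.* We have $\lambda\to\infty$, $T/N\to1$, $\epsilon=\lambda/\kappa\to0$ and $\gamma T\to\infty$. Also $N\gamma^2/r^2=O(N^{-1/2}\log^4N)$, and for large $N$,
$$\mu\gamma n_0\ge\mu\sqrt\lambda\log N\ge\log(1/\gamma).$$
Apply Theorem 2.1 conditionally on $\theta_0$. Since $\mathbb E\psi_f^4\le C$ and $T/N\to1$, we obtain (1). Lyapunov's central limit theorem gives normality.

The same argument gives (1) on each of the $B$ parts, and averaging these expansions gives (1) for $\bar f$. The leading terms of the $B$ expansions are independent, so the standardized estimates converge jointly to $\mathcal N(0,I_B)$. The continuous mapping theorem gives the $t_{B-1}$ limit. ∎

*Proof of Theorem 2.3.* Condition on $\theta_0$, and assume that $\delta$ is small. Let $\tilde g$ and $\tilde f$ be the Taylor polynomials, and let $\tilde H(\theta)=-\mathbb E\nabla\tilde g(\theta;Z)$.

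A complex vector satisfies $\|\mathrm{Re}\,b\|+\|\mathrm{Im}\,b\|\le\sqrt2\|b\|$. Hence, for complex unit vectors $a,b$ and complex $\theta$ with $\|\theta-\theta_0\|\le r/2$,
$$\|a^\top\nabla\tilde g(\theta;Z)b\|_4\le\sum_{j=1}^{s-1}\frac{2^{(j+1)/2}Kj!\,r^{1-j}(r/2)^{j-1}}{(j-1)!}\le2K\sum_{j\ge1}j\,2^{-(j-1)/2}\le C .$$
In the same way, $\|\nabla\tilde f\|\le C$ on this ball. These constants do not depend on $s$. Taylor's formula gives, for real unit $a$,
$$\big\|a^\top(\tilde g-g)(\theta_\star;Z)\big\|_4\le Kr\delta^s,\qquad|(\tilde f-f)(\theta_\star)|\le r\delta^s. \tag{18}$$

The first derivatives of $\tilde g$ and $\tilde f$ at $\theta_0$ are those of $g$ and $f$. Use the hypothesis with $j=2$, together with (11) centered at $\theta_0$. For $\|\theta-\theta_\star\|\le r\delta$, this gives
$$\|\tilde H(\theta)-H\|+\|\nabla\tilde f(\theta)-\nabla f(\theta_\star)\|\le C\delta. \tag{19}$$
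By (18) and (19), the map $\theta\mapsto\theta+H^{-1}\mathbb E\tilde g(\theta;Z)$ is a $\frac12$-contraction of the closed real ball of radius $2Kr\delta^s/\mu$ around $\theta_\star$ into itself. Its fixed point $\tilde\theta$ is a root of $\mathbb E\tilde g$.

The functions $\tilde g$ and $\tilde f/C$ satisfy Assumption 2.1 around $\tilde\theta$, with radius $r/4$ and constants depending only on $K$ and $\mu$. Theorem 2.1 therefore applies to them, exactly as in the preceding proof.

It remains to compare the two problems. By (18),
$$|\tilde f(\tilde\theta)-f(\theta_\star)|\le Cr\delta^s=o_P(N^{-1/2}).$$
Both influence functions are centered, and by (18) and (19) their $L^2$ distance is at most $C\delta$. Their normalized sums thus differ by $o_P(1)$. This proves (1), and the other conclusions follow as before. ∎

### B.3 The lower bound

*Proof of Theorem 2.4.* Here $c$ and $C$ are absolute constants, and $p$ is large in terms of $\alpha$. Put
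$$\beta=\frac\alpha{20},\qquad k=\Big\lfloor\frac{\beta\log p}{\log102}\Big\rfloor,\qquad m=\lceil p^{1-\alpha/3}\rceil,\qquad R=\lceil p^{1-2\alpha/3}\rceil .$$
We hide a chain of $k$ directions in the design. The parameter has a component of size at least $p^{-\beta}$ along the last direction, but information travels along the chain too slowly for the estimator to find it.

**Step 1: the models.** Let $V=(v_1,\dots,v_k)$ have independent uniform unit columns. Given $V$, an observation is
$$X=G+\sum_{j=1}^k\zeta_jv_j,\qquad Y=\xi_0,\qquad\zeta_j=\frac{\xi_{j-1}+\xi_j}{10},$$
where $G\sim\mathcal N(0,I)$ and $\xi_0,\dots,\xi_k\sim\mathcal N(0,1)$ are independent.

This is a normal linear model with $\Sigma=I+VQV^\top$ and $\theta_\star=\Sigma^{-1}v_1/10$. Here $Q$ is tridiagonal, with diagonal entries $2/100$ and off-diagonal entries $1/100$.

Let $\Gamma=V^\top V$, and call $V$ *good* if $\|\Gamma-I\|\le p^{-1/3}$. Since $\mathbb E\|\Gamma-I\|_F^2\le k^2/p$, this has probability tending to one. For good $V$, the model belongs to $\mathcal L_p$, and
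$$V^\top\Sigma^{-1}V=\Gamma(I+Q\Gamma)^{-1}=(I+Q)^{-1}+O(p^{-1/3}).$$
By Cramer's rule and Hadamard's inequality, the $(k,1)$ entry of $(I+Q)^{-1}$ has modulus $100^{1-k}/\det(I+Q)\ge100\cdot102^{-k}$. Therefore, for good $V$,
$$|v_k^\top\theta_\star|\ge p^{-\beta}. \tag{20}$$

**Step 2: Fisher information.** In Steps 2–5 we fix the random seed of the estimator and average over all $V$. Divide the stream into blocks of $m$ observations, padding the last block with unused observations. Let $\Pi_t$ list the memory states at the ends of the first $t$ blocks, and let $P_V(\Pi_t)$ be its likelihood. This likelihood is smooth in $V\in\mathbb R^{p\times k}$, and the set of transcripts with positive likelihood does not depend on $V$. Define
$$b_j(t)=p^{-2}\,\mathbb E\|\nabla_{v_j}\log P_V(\Pi_t)\|^2 .$$

The logarithmic Sobolev inequality on the sphere (Mueller and Weissler, 1982) states that, for smooth $\varphi>0$ and the uniform probability measure,
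$$\mathbb E[\varphi\log\varphi]-\mathbb E\varphi\log\mathbb E\varphi\le\frac1{2(p-1)}\,\mathbb E\frac{\|\nabla\varphi\|^2}\varphi .$$
It holds with the same constant on products of spheres. Apply it to the likelihood of each transcript and sum. For $\mathcal J\subseteq\{1,\dots,k\}$, this gives
$$I(v_{\mathcal J};\Pi_t\mid v_{\mathcal J^c})\le p\sum_{j\in\mathcal J}b_j(t). \tag{21}$$

Fix a block $t$ with data $D=(X,Y)$. From now on $X$ and $G$ are $m\times p$ matrices, and $Y,\xi_j,\zeta_j\in\mathbb R^m$. The score for $v_j$ in the complete data $(X,\xi)$ is $G^\top\zeta_j$. Scores of successive states are martingale differences given $V$, so
$$b_j(t)-b_j(t-1)=p^{-2}\,\mathbb E\|S\|^2,\qquad S=S(V,\Pi_t)=\mathbb E[G^\top\zeta_j\mid V,\Pi_t]. \tag{22}$$
By Jensen's inequality, each increment is at most $m/p$.

For $j\ge2$ we prove a better bound. Fix such a $j$, and put
$$\mathcal J=\{j-1,j,j+1\}\cap\{1,\dots,k\},\qquad\bar b=\sum_{i\in\mathcal J}b_i(t-1).$$

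**Step 3: a block reveals little about $\zeta_j$.** We claim that
$$I(\zeta_j;D,\Pi_{t-1})\le Cm\,(\bar b+m/p). \tag{23}$$
Let $\mathcal H$ consist of $\Pi_{t-1}$, $v_{\mathcal J^c}$ and all $\xi_i$ with $i\ne j-1,j$. It is independent of $(\xi_{j-1},\xi_j)$. Since $j\ge2$, the data $D$ are a function of $\mathcal H$ and
$$X'=G+\sum_{i\in\mathcal J}\zeta_iv_i^\top .$$
Thus the left-hand side of (23) is at most
$$I(\xi_{j-1},\xi_j;X'\mid\mathcal H)\le\mathbb E\,\mathrm{KL}\big(\mathrm{Law}(X'\mid\mathcal H,\xi)\,\|\,\mathcal N\big).$$

Expand this relative entropy over the $m$ rows. Let $\mathcal G_l$ consist of $\Pi_{t-1}$, $v_{\mathcal J^c}$ and the first $l-1$ rows of $(X',\xi)$. Row $l$ of $\xi$ is independent of $(V,\mathcal G_l)$. The conditional law of row $l$ of $X'$ is a mixture of laws $\mathcal N(w,I)$, where $w=\sum_{i\in\mathcal J}\zeta_{il}v_i$ and $v_{\mathcal J}$ has its posterior law given $\mathcal G_l$.

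Let $v'_{\mathcal J}$ be an independent draw from this posterior, and define $w'$ accordingly. Put $\Lambda=(\sum_{i\in\mathcal J}|\zeta_{il}|)^2$, so that $|w^\top w'|\le\Lambda$. Write $\mathbb E_l$ for the posterior expectation. The relative entropy of the mixture is at most its $\chi^2$ divergence, which equals
$$\mathbb E_le^{w^\top w'}-1\le\Lambda\sum_{i\in\mathcal J}\|\mathbb E_lv_i\|^2+\Lambda^2e^\Lambda\sum_{i,i'\in\mathcal J}\mathbb E_l(v_i^\top v'_{i'})^2 .$$
Here we used $e^x\le1+x+x^2e^{|x|}$.

Apply Lemma A.5(i), first with $u$ the direction of $\mathbb E_lv_i$ and then with $u=v'_{i'}$. Every term in the two sums has expectation at most $4(I(v_{\mathcal J};\mathcal G_l)+1)/p$. Each earlier row carries at most $\mathbb E\|w\|^2/2\le C$ nats about $v_{\mathcal J}$, so (21) gives
$$I(v_{\mathcal J};\mathcal G_l)\le p\bar b+Cm .$$
Finally, $\Lambda$ is independent of $\mathcal G_l$ and is stochastically dominated by $\chi^2_4/10$. Hence $\mathbb E(\Lambda+\Lambda^2e^\Lambda)\le C$. Summing over $l$ proves (23).

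**Step 4: the memory constraint.** Draw $R$ conditionally independent copies $(V^l,\xi^l,G^l)$ of $(V,\xi,G)$ given $(D,\Pi_{t-1})$, and put $S^l=S(V^l,\Pi_t)$. By Gram–Schmidt, choose orthonormal vectors $e^1,\dots,e^R$ such that $S^l\in\mathrm{span}(e^1,\dots,e^l)$ and $e^l$ is a function of $(\Pi_t,V^1,\dots,V^l)$.

Conditioning on $\xi$ and using convexity gives
$$\mathbb E\,\mathrm{KL}(\mathrm{Law}(D\mid V)\,\|\,\mathcal N)\le\tfrac12\,\mathbb E\Big\|\sum_i\zeta_iv_i^\top\Big\|_F^2\le mk .$$
Since $D$ is independent of $\Pi_{t-1}$ given $V$, the number $mk$ also bounds both $I(D;V\mid\Pi_{t-1})$ and $\mathbb E\,\mathrm{KL}(\mathrm{Law}(D\mid\Pi_{t-1})\|\mathcal N)$. Conditional independence of the copies gives
$$I(D;V^1,\dots,V^R\mid\Pi_{t-1})\le Rmk .$$
The new memory state adds at most $p^{2-\alpha}\le Rm$ nats. By the chain rule,
$$\mathbb E\,\mathrm{KL}\big(\mathrm{Law}(X\mid\Pi_t,V^1,\dots,V^R)\,\|\,\mathcal N\big)\le3Rmk .$$
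Lemma A.5(ii), with a projection of rank $Rm$, now gives $\sum_l\mathbb E\|Xe^l\|^2\le CRmk$. Fix an index $l$ such that
$$\mathbb E\|Xe^l\|^2\le Cmk. \tag{24}$$

Copy $l$ has the same joint law with $(D,\Pi_{t-1})$ as the original variables, so we may compute (22) from it. We drop its superscript, except on $e^l$.

Let $P$ be the orthogonal projection onto $\mathrm{span}(Xe^1,\dots,Xe^{l-1})$. Given $(D,\Pi_{t-1})$, it is independent of $\zeta_j$. Apply Lemma A.5(ii) to the standard Gaussian vector $\sqrt{50}\,\zeta_j$, and use (23). This gives
$$\mathbb E\|P\zeta_j\|^2\le C\big(R+m\bar b+m^2/p\big). \tag{25}$$

Since $G=X-\sum_i\zeta_iv_i^\top$ and $S\in\mathrm{span}(e^1,\dots,e^l)$,
$$\mathbb E\|S\|^2=\mathbb E\,\zeta_j^\top GS\le\mathbb E\big[\|S\|\,\Xi\big],$$
where
$$\Xi=\|X\|\,\|P\zeta_j\|+\|Xe^l\|\,\|\zeta_j\|+\|\zeta_j\|\sum_i\|\zeta_i\| .$$
By the Cauchy–Schwarz inequality, $\mathbb E\|S\|^2\le\mathbb E\,\Xi^2$.

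Outside an event of probability $(k+1)e^{-cm}$, we have $\|G\|\le3\sqrt p$ and $\max_i\|\zeta_i\|\le\sqrt m$, and hence $\|X\|\le4\sqrt p$. The exceptional event contributes $o(1)$ to $\mathbb E\,\Xi^2$, because $\mathbb E\,\Xi^4$ is polynomial in $p$. By (24) and (25),
$$\mathbb E\|S\|^2\le C\big(pR+pm\bar b+m^2k^2\big).$$
With $\eta=k^2p^{-\alpha/3}<1$, equation (22) therefore gives, for $j\ge2$,
$$b_j(t)-b_j(t-1)\le C\,\frac mp\Big(\sum_{|i-j|\le1}b_i(t-1)+\eta\Big). \tag{26}$$

**Step 5: solving the recursion.** Put $w_j=\eta^{(j-1)/(k-1)}$. Then $w_1=1$, $w_k=\eta$, and $w_{j-1}/w_j\le C$ by the choice of $k$. Let
$$\Psi(t)=1+\max_jb_j(t)/w_j .$$
By (26), and by the bound $m/p$ for $j=1$, we have $\Psi(t)\le(1+Cm/p)\Psi(t-1)$, with $\Psi(0)=1$. At the end of the stream,
$$b_k\le\eta\,e^{C(N+m)/p}\le p^{-\alpha/4},$$
provided that $c_0$ is a small enough absolute constant.

Let $u=\hat\theta/\|\hat\theta\|$, with $u=0$ if $\hat\theta=0$. Since the columns of $V$ are independent, (21) gives $I(u;v_k)\le pb_k$. By Lemma A.5(i),
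$$\mathbb E(u^\top v_k)^2\le8p^{-\alpha/4}. \tag{27}$$
This holds for every seed, and hence for the randomized estimator.

**Step 6: conclusion.** Suppose that the theorem fails. Then, for every good $V$ and every unit vector $a$,
$$\mathbb P\big(|a^\top(\hat\theta-\theta_\star)|>p^{\beta-1/2}\,\big|\,V\big)<1/10. \tag{28}$$
A uniform unit vector $a$ satisfies $\mathbb P(|a^\top x|\ge\|x\|/(10\sqrt p))\ge9/10$ for every fixed $x$. Averaging (28) over $a$ shows that $\|\hat\theta-\theta_\star\|\le10p^\beta$ with conditional probability at least $8/9$.

Taking $a=v_k$ in (28) and using (20) shows that $|v_k^\top\hat\theta|\ge p^{-\beta}/2$ with conditional probability at least $9/10$. When both events occur, $|u^\top v_k|\ge p^{-2\beta}/22$. Hence
$$\mathbb E(u^\top v_k)^2\ge cp^{-4\beta}=cp^{-\alpha/5},$$
which contradicts (27) for large $p$. ∎

## C Appendix: Applications

*Proof of (8).* Let $d_n$ be the mean squared error after $n$ pilot steps, and let $L=K^2p/\mu^2$. Projection onto $\Theta$ is nonexpansive, so (7) gives
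$$d_n\le(1-2/n)d_{n-1}+L/n^2 .$$
Thus $d_1\le L$, and $d_n\le L/n$ follows by induction. ∎

*Proof of Theorem 3.1.* Constants now depend only on $A$. Let $\|\theta\|\le A$ and $\|a\|=1$. By (9) and the Cauchy–Schwarz inequality, there is a constant $L$ such that
$$\mathbb E\big[(a^\top X)^2\mathbf 1\{|X^\top\theta|\le L\}\big]\ge1/(2A).$$
In each case $h'$ is positive and continuous. Hence $H(\theta)=\mathbb E[h'(X^\top\theta)XX^\top]\succeq\mu I$ on $\Theta=\{\|\theta\|\le A\}$, for a constant $\mu>0$. Hölder's inequality and (9) bound $\|a^\top g(\theta;Z)\|_4$ on $\Theta$. Thus (7) and Assumption 2.1(c) hold, and the pilot of Section 3.1 is available.

(i) The function $g$ is entire, and $\nabla g=-h'(X^\top\theta)XX^\top$. The factor $|h'(X^\top\theta)|$ equals $1$ or $\exp(X^\top\mathrm{Re}\,\theta)$. Each of its moments is bounded uniformly on $\mathbb B(1)$. Hölder's inequality gives Assumption 2.1 with $r=1$, and Theorem 2.2 applies.

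(ii) Condition on $\theta_0$. The function $g^\circ$ is entire and satisfies Assumption 2.1(b) with $r=1$, as in (i). With $\eta=X^\top\theta_\star$, the logistic model gives
$$\mathbb E[\tilde Ye^{-\tilde Y\eta/2}\mid X]=0,\qquad\mathbb E[e^{-\tilde Y\eta/2}\mid X]=1/\cosh(\eta/2).$$
Put $\varrho=\cosh(\eta/2)/\cosh(X^\top\theta_0/2)$. Then
$$\mathbb Eg^\circ(\theta_\star;Z)=0,\qquad g^\circ(\theta_\star;Z)=\varrho\,g(\theta_\star;Z),\qquad-\mathbb E\nabla g^\circ(\theta_\star;Z)=\mathbb E[\varrho\,h'(\eta)XX^\top].$$
Since $|\log\varrho|\le|X^\top(\theta_0-\theta_\star)|/2$, we have $\|\varrho-1\|_4\le C\delta$. For small $\delta$, Assumption 2.1(c) therefore holds for $g^\circ$. The centered influence functions of $g^\circ$ and $g$ differ by at most $C\delta$ in $L^2$. The proof of Theorem 2.2, which is conditional on $\theta_0$, now gives the claim.

(iii) The logistic function is bounded and holomorphic on the strip $|\mathrm{Im}\,\eta|\le1$. Hence $|h^{(j)}|\le Cj!$ on the real line. By Hölder's inequality and (9), for $1\le j\le s$,
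$$\big\|a^\top\nabla^jg(\theta;Z)[b_1,\dots,b_j]\big\|_4\le Cj!\,\big(C\sqrt{j+1}\big)^{j+1}\le Kj!\,\big(C'\sqrt s\big)^{j-1}.$$
The derivative bounds of Theorem 2.3 thus hold with $r=1/(C'\sqrt s)$. For $s=\lceil\log N\rceil$, condition (6) becomes $p\log^2N=o(N)$. The pilot gives $\delta\le1/e$ with probability tending to one, and on this event $\sqrt N\,r\,\delta^s\le N^{-1/2}$. Theorem 2.3 applies. ∎
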